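\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}
\newcommand{\V}{\mathbb V}\newcommand{\T}{\mathbb T}
\newcommand{\ft}{\mathfrak t}\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Modularity in every dimension]{Hyperk\"ahler manifolds with Hitchin asymptotics:\\ modularity in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
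Fredrickson, Mazzeo, Swoboda and Weiss showed that the $SU(2)$ Hitchin moduli spaces on the four-punctured sphere realize almost all Torelli parameters of ALG-$D_4$ gravitational instantons. We prove an exhaustion theorem in arbitrary rank and genus, for the metrics themselves and with no missing parameters. Fix a punctured curve and a rank $n$, excluding three cases in genus one. Suppose that a hyperk\"ahler manifold has a proper holomorphic Lagrangian fibration over the Hitchin base which is asymptotic to the Hitchin system along an open set of complex rays. Then it is a parabolic $SU(n)$ Hitchin moduli space with its $L^2$ metric. We assume neither completeness, nor algebraicity, nor the existence of a section.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a compact Riemann surface $C$ of genus $g_C$, a set $D\subset C$ of $N\ge1$ points, and a rank $n\ge2$. Attach real weights $\alpha_p$ and complex masses $m_p$ to each $p\in D$. The solutions of the $SU(n)$ Hitchin equations
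\[
F_A+[\varphi,\varphi^*]=0,\qquad \bar\partial_A\varphi=0
\]
with these singularities form a moduli space $\M(\alpha,m)$. When the parameters avoid a union of codimension-three planes, this is a complete hyperk\"ahler manifold of complex dimension $2d$, where
\[
d=(n^2-1)(g_C-1)+\tfrac12Nn(n-1).
\]
It is fibered in abelian varieties over a vector space $B$ of dimension $d$. Far out along a general ray in $B$, these abelian varieties no longer see $\alpha$ or $m$. We ask whether the spaces $\M(\alpha,m)$ account for all hyperk\"ahler manifolds with this behavior at infinity.

\medskip
\noindent\emph{Gravitational instantons.} For $d=1$ this question is part of Boalch's Modularity Conjecture. Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW} computed the periods of $\M(\alpha,m)$ in rank two on the four-punctured sphere. They proved that these fill an open dense subset of the ALG-$D_4$ period domain of Chen--Viaclovsky--Zhang \cite{CVZ}, and they announced the ALG property for a sequel. Dimakis, Fredrickson and Yae \cite{DFY} proved that the periods are affine linear in every rank and genus, and obtained the analogous density statement in types $E_6,E_7,E_8$. Cao \cite{Cao1,Cao2} proved the conjecture for these three types and for the seven wild types. The passage from periods to metrics in these works rests on the classification of gravitational instantons, which is special to real dimension four.

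Throughout the paper we assume
\begin{equation}\label{eq:range}
d>0,\qquad\text{and}\qquad (n-1)N\ge3\ \text{ if } g_C=1 .
\end{equation}
The parameter set $\cR$ and the word ``asymptotic'' are defined below.

\begin{thm}\label{thm:main}
A connected hyperk\"ahler manifold is asymptotic to the Hitchin system of $(C,D,n)$ if and only if it is isomorphic to $\M(\alpha,m)$ for some $(\alpha,m)\in\cR$, by a map preserving the metric and $I,J,K$. In particular, it is complete, and it is quasi-projective for $I$.
\end{thm}

The smallest case removes the word ``nearly'' from \cite[Theorem 1.1]{FMSW}, without using the sequel to that paper.

\begin{cor}\label{cor:D4}
After scaling and hyperk\"ahler rotation, every ALG-$D_4$ gravitational instanton is an $SU(2)$ Hitchin moduli space on a four-punctured sphere.
\end{cor}

\begin{rem}
In genus one, \eqref{eq:range} excludes $(n,N)=(2,1),(2,2),(3,1)$. The first exclusion is necessary. Up to scale it has the asymptotics of a four-punctured sphere, so twelve parameters occur, and the torus supplies only three. We do not decide the other two cases. We treat full flags only, and for $d\geq2$ the existence of the fibration is a hypothesis.
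\end{rem}

\subsection{Fixed data}
Let $\ft\subset\R^n$ be the trace-free subspace, and let $(\alpha,m)\in\ft^N\times\ft_\C^N$. The \emph{roots} of the first and second kind are the affine functions
\[
\rho(\alpha)=\alpha_{p,j}-\alpha_{p,i}+k\quad(i\ne j),\qquad
\rho(\alpha)=\sum_{p\in D}\sum_{i\in I_p}\alpha_{p,i}+k .
\]
Here $k\in\Z$, and the sets $I_p\subset\{1,\dots,n\}$ have a common size $0<r<n$. Writing $\dot\rho$ for the linear part of $\rho$, put
\[
\cR=\{(\alpha,m): (\rho(\alpha),\dot\rho(m))\neq(0,0)\text{ for every root }\rho\}.
\]
For $n=2$ and $N=4$ this is the set $\widetilde{\cR}^{\mathrm{full}}$ of \cite{FMSW}, with the weights centered. Following Biquard--Boalch \cite{BB}, $\M(\alpha,m)$ consists of the solutions modeled at $p$ on $A=d+i\alpha_p\,d\arg z$ and $\varphi=m_p\,dz/z$, modulo gauge transformations with diagonal limits. Two weights may coincide, provided that their masses differ. We normalize the metric as in \cite{FMSW}.

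Put $L=K_C(D)$. The Hitchin base is $B=\bigoplus_{k=2}^nH^0(L^k(-D))$. For $s\in\C^\times$, let $R_s$ act on its $k$th summand by $s^k$. Let $B^\circ=B\setminus\Delta$ be the locus of smooth spectral curves for $m=0$.

\subsection{Hyperk\"ahler preliminaries}
Let $X$ be hyperk\"ahler, with $\omega=\omega_I$ and $\Omega=\omega_J+i\omega_K$. Let $h:X\to B$ be proper, surjective and $I$-holomorphic, with connected Lagrangian general fiber. A covector $\sigma$ on $B$ is $\Omega$-dual to a vertical vector field $V_\sigma$, whose time-one flow we write as $x\mapsto x+\sigma$. Over the regular values, the stabilizers form the \emph{period lattice} $\Lambda_X\subset T^*B$. Its local sections are closed holomorphic $1$-forms $\lambda_\gamma$, indexed by the $1$-cycles $\gamma$ of the fiber.

The period lattice of $\M(\alpha,m)$ depends only on $m$, and we call it $\Lambda_m$. It carries the polarization $\theta$ given by the intersection form of the spectral curve. We have $R_t^*\Lambda_{tm}=t\Lambda_m$. Accordingly, for any $X$ we put
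\[
\Lambda^t=t\,R_{1/t}^*\Lambda_X,\qquad t\in\C^\times .
\]

\begin{defn}\label{def:asy}
$X$ is \emph{asymptotic to the Hitchin system} if it admits such a map $h$, together with a ball $U\subset B^\circ$, such that $h$ is smooth over $R_{1/t}U$ for all small $t\in\C^\times$ and:
\begin{itemize}
\item[(A1)] $\Lambda^t\to\Lambda_0$ uniformly on $U$ as $t\to0$, and under the resulting identification of lattices the K\"ahler class of the fibers is $4\pi^2\theta$;
\item[(A2)] over $R_{1/t}U$, the norm of $dh$ is bounded by a power of $1/|t|$.
\end{itemize}
\end{defn}

Nothing is assumed about the singular fibers, and (A2) does not ask the metric on the fibers to converge.

\subsection{Why are there no other parameters?}
This paragraph is only motivation. The prepotential of the special K\"ahler metric on $B$ has weight two, and every coordinate on $B$ has weight at least two. A nonconstant correction which is negligible at infinity must therefore be singular along $\Delta$. We will see that its singular part is governed by $N(n-1)$ numbers, which is the number of masses. This way of counting comes from Seiberg--Witten theory; see \cite{ALLM} for one-dimensional bases. The model for Theorem \ref{thm:main} is Kronheimer's classification of ALE spaces \cite{Kr}.

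\subsection{Organization of the paper}
\begin{itemize}
\item[\S\ref{sec:torelli}] We compute the Torelli parameters and find a curve for each wall.
\item[\S\ref{sec:lattice}] We show that $N(n-1)$ numbers determine $\Lambda_X$.
\item[\S\ref{sec:torsor}] We show that $\Lambda_X$ determines $X$ bimeromorphically.
\item[\S\ref{sec:surj}] We recover the masses and the weights.
\item[\S\ref{sec:metric}] We identify the metric and finish the proof.
\end{itemize}
By \eqref{eq:range}, $d=1$ only for $(g_C,n,N)=(0,2,4)$ and $(0,3,3)$. A \emph{component} of a discriminant always means one of codimension one.

\section{Torelli parameters and chamber structure}\label{sec:torelli}

In this section we collect what is needed about the Hitchin spaces themselves. The methods are known, but we need the statements for all of $\cR$.

\subsection{Higgs bundles and spectral curves}
Permuting the pairs $(\alpha_{p,i},m_{p,i})$, or adding an integer vector in $\ft$ to $\alpha_p$, does not change $\M(\alpha,m)$. We therefore always take $\alpha$ in
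\[
\fa_m=\{\alpha:\ \alpha_{p,i}<\alpha_{p,j}<\alpha_{p,i}+1\text{ whenever }i<j\text{ and }m_{p,i}=m_{p,j}\}.
\]
Consider bundles $E$ with trivial determinant, with a trace-free field $\varphi:E\to E\otimes L$ and decreasing full flags over $D$. The residue at $p$ is required to preserve the flag and to act on its $i$th graded line $G_{p,i}$ by $m_{p,i}$. Stability means that every proper invariant subbundle has negative parabolic degree. We use the following results for $(\alpha,m)\in\cR$.

\begin{itemize}
\item[(H1)] $\M(\alpha,m)$ is a complete hyperk\"ahler manifold. For $I$ it is the moduli space of these stable objects, and $\Omega$ is the usual algebraic symplectic form \cite{Si,BB}.
\item[(H2)] It is connected and quasi-projective of dimension $2d$, and the Hitchin map is projective with Lagrangian fibers. Over a smooth spectral curve $\pi:\Sigma_b\to C$ the fiber is a translate of the Prym variety. Its period forms are
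\begin{equation}\label{eq:periods}
\lambda_\gamma=\mathrm{const}\cdot d\oint_\gamma y,\qquad \gamma\in\ker\big(H_1(\Sigma_b,\Z)\to H_1(C,\Z)\big),
\end{equation}
where $y$ is the tautological form \cite{Yo,Mar,LM}.
\item[(H3)] For generic weights in the open alcove, the cohomology is independent of $m$, compatibly with restriction from the family \cite{HRV,DFY}. For $GL_n$ it is generated by the classes $c_1(G_{p,i})$ and the K\"unneth components of the Chern classes of a universal bundle $\mathbb E$ \cite{LL}.
\end{itemize}
A Hecke modification and a small perturbation of $\alpha$ reduce algebraic statements about $\M(\alpha,m)$ to the case of generic weights in the open alcove. We identify the affine Hitchin base with $B$, choosing its origin polynomially and equivariantly in $m$. The Hitchin map has a rational section, built from a point of $\Sigma_b$ over $D$ and a line bundle on $C$.

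Write $b=(b_2,\dots,b_n)$, and let $H_p\subset B$ be the hyperplane on which $b_n\in H^0(L^n)$ vanishes twice at $p$. Let $T_\delta$ denote the transvection in a cycle $\delta$.

\begin{lem}\label{lem:disc}
Suppose $d\ge2$.
\begin{enumerate}
\item The components of $\Delta$ are the $H_p$ and at most one other. The general curve over each is integral with a single node. For every $m$, the curves which are neither smooth nor of this type lie in codimension at least two.
\item The vanishing cycle $\delta$ of a component lies in $\Lambda_0$, and $\theta(\delta,\gamma)=1$ for some $\gamma\in\Lambda_0$. The monodromy is $T_\delta^e$, with $e=n$ on $H_p$ and $e=1$ otherwise. The generalized Prym variety of the nodal curve is connected.
\item For general $b\in H_p$, the map $H_1(\Sigma_b\setminus\pi^{-1}D,\Z)\to H_1(C\setminus D,\Z)$ is onto, unless $(g_C,n,N)=(0,2,5)$.
\end{enumerate}
\end{lem}

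\begin{proof}
By degree, $L^n(-D)$ is very ample, and $L^{n-1}(-D)$ is base point free if $n\ge3$. For $n\ge3$ the spectral curves over $C\setminus D$ are therefore hyperplane sections of an embedded surface. For $n=2$ their branch divisors are hyperplane sections of $C$. In either case, the curves singular over $C\setminus D$ lie in an irreducible dual variety. If it is a hypersurface, its general member has one node, smoothed to first order.

A curve is singular over $p$ exactly when $b\in H_p$. Near a general point of $H_p=\{z=0\}$, the local equation is
\[
y^n+x(z+cy+c'x+\cdots)=0,
\]
with $c\neq0$ if $n\ge3$, and $c=0\ne c'$ if $n=2$. This has a node at $z=0$, and its critical value vanishes to order $n$ in $z$. By Bertini there is no other singularity. Spectral curves of degrees $r$ and $n-r$ have intersection number $r(n-r)\deg L\ge2$, so a curve with one node is integral. The last claim of (1) follows by rescaling $m$ to $0$ and using semicontinuity of dimension.

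Suppose that the first homology of the normalization does not surject onto $H_1(C)$, or that (3) fails. Then the normalization factors through a nontrivial cyclic cover of $C$ which is \'etale, or \'etale off $D$, respectively. Away from $H_p$, total ramification at $p$ excludes the first possibility. On $H_p$ the ramification type $(n-1,1)$ excludes both if $n\ge3$. If $n=2$, both are excluded by a branch point outside $D$. Such a point exists except in the case $(0,2,5)$, where $C$ has no \'etale covers.

This proves (3) and the connectedness. To find $\gamma$, take a cycle meeting $\delta$ once, and subtract a cycle disjoint from $\delta$ with the same image in $H_1(C)$.
\end{proof}

\subsection{Second cohomology and periods}
Define
\[
\ell_{p,i}=c_1(G_{p,i})-\frac1n\sum_jc_1(G_{p,j}),\qquad
\kappa(\beta)=-\mathrm{ch}_2(\mathbb E)/[C]-\beta\cdot\ell\qquad(\beta\in\ft^N).
\]
On a smooth fiber the classes $\ell_{p,i}$ vanish, and $\kappa(\beta)$ restricts to $\theta$ by Grothendieck--Riemann--Roch. Let $\V=\mathrm{Hom}(\Lambda_0,\C)$, a local system on $B^\circ$.

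\begin{lem}\label{lem:H2}
\begin{enumerate}
\item The map $(c,\beta)\mapsto c\,\kappa(0)-\beta\cdot\ell$ is an isomorphism from $\R\times\ft^N$ to $H^2(\M(\alpha,m),\R)$.
\item If $d\ge2$, then $H^0(B^\circ,\V)=0$ and $I\!H^1(B,\V)=0$. The latter means that a class in $H^1(B^\circ,\V)$ vanishes if it vanishes on a meridian of each component of $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
By (H3) we may take $m=0$. Let $\M^\circ$ be the part of $\M$ over $B^\circ$. The finite group $\mathrm{Jac}(C)[n]$ acts on the fibers of $\M^\circ$ by translations, so it acts trivially on $H^*(\M^\circ,\R)$. It preserves each divisor over $\Delta$, since it acts through a connected generalized Prym variety. Hence it acts trivially on $H^1(\M)$ and $H^2(\M)$, and these groups come from the $GL_n$ moduli space. Normalize $\mathbb E$ so that one $G_{p,i}$ is trivial. Then (H3) shows that $H^1(\M)=0$ and that the map in (1) is onto.

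If $d=1$, then $\M$ retracts to a fiber of type $I_0^*$ or $IV^*$. Thus $b_2$ is $5$ or $7$, which is $N(n-1)+1$. If $d\ge2$, push forward a line bundle from the normalization of a general curve in $H_p$. Its residue at $p$ has Jordan type $(n-1,1)$, so its invariant flags form a chain of $n-1$ lines. The degrees of $\beta\cdot\ell$ on these lines are $\beta_{p,i}-\beta_{p,i+1}$. Together with restriction to a fiber, this gives injectivity.

By the decomposition theorem, $H^0(B^\circ,\V)$ embeds in $H^1(\M)$. Likewise $I\!H^1(B,\V)$ embeds in $H^2(\M)$, as a space of classes which vanish on the fibers and restrict injectively to $\M^\circ$. By (1), such classes have the form $\beta\cdot\ell$. Over $B^\circ$ the residues are regular nilpotent and give isomorphisms $G_{p,i}\to G_{p,i+1}$. So $\beta\cdot\ell$ vanishes on $\M^\circ$, which proves (2).
\end{proof}

\begin{prop}\label{prop:periods}
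On $\M(\alpha,m)$ we have $[\omega]=4\pi^2\kappa(\alpha)$ and $[\Omega]=8\pi^2i\,m\cdot\ell$.
\end{prop}

In the open alcove, this dependence on the parameters is due to \cite{FMSW,DFY}. Our second constant agrees up to a phase with \cite{DFY} and differs from the one in \cite{FMSW}. We use only that it is nonzero.

\begin{proof}
The moduli space is the hyperk\"ahler quotient of an affine space $\mathcal A$ by a gauge group $\mathcal G$ \cite{BB}. With $\Phi=\varphi-\varphi^*$, the forms on $\mathcal A$ are
\[
\omega=\int\tr(-\dot A_1\wedge\dot A_2+\dot\Phi_1\wedge\dot\Phi_2),\qquad
\Omega=2i\int\tr(\dot A_1\wedge\dot\varphi_2-\dot A_2\wedge\dot\varphi_1).
\]
Map a closed oriented surface $S$ to $\M$, and pull back $\mathbb E$. Near $S\times\{p\}$ this bundle splits according to the eigenvalues of the residue. Identify it smoothly with $\bigoplus_iG_{p,i}$, respecting this splitting and the flag. Choose a metric equal there to $\bigoplus_i|z|^{2\alpha_{p,i}}k_{p,i}$, where $k_{p,i}$ is a metric on $G_{p,i}$. As $\alpha\in\fa_m$, the resulting pairs differ from the model by decaying terms. We obtain a principal $\mathcal G$-bundle $P\to S$. The harmonic metrics give a section of $P\times_{\mathcal G}\mathcal A$ consisting of solutions.

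Any section, together with any connection on $P$, defines a connection $\mathbf A$ on $S\times(C\setminus D)$, with curvature $\mathbf F$. Integrate the two forms
\[
\tfrac12\tr(\mathbf F\wedge\mathbf F)-\tfrac12d\tr(\Phi\wedge d_{\mathbf A}\Phi),\qquad -2i\,d\tr(\varphi\wedge\mathbf F)
\]
over $C\setminus D$. On coordinate vector fields of $S$, the results are
\[
\omega(v_1,v_2)+\int\tr\big(\mathbf F_{12}(F_A+[\varphi,\varphi^*])\big),\qquad
\Omega(v_1,v_2)-2i\int\tr(\mathbf F_{12}\,\bar\partial_A\varphi),
\]
where $v_1,v_2$ are the covariant derivatives of the section. These are the Chern--Weil forms of the equivariant extensions of $\omega$ and $\Omega$ by their moment maps. Their integrals over $S$ are thus independent of the section and the connection. For the section of solutions, they are the periods.

Now choose data which near the punctures are exactly the model, coupled to connections on the $G_{p,i}\to S$. There $d_{\mathbf A}\Phi=0$. So the first integral is $-4\pi^2$ times the parabolic second Chern character, that is, $4\pi^2\kappa(\alpha)\cdot S$. By Stokes' theorem the second is $(-2i)(-2\pi i)^2\,(m\cdot\ell)\cdot S$.
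\end{proof}

\subsection{Curves attached to the walls}
For fixed $m$, a \emph{chamber} is a connected component of $\{\alpha\in\fa_m:(\alpha,m)\in\cR\}$. The complex manifold $\M(\alpha,m)$ depends only on the chamber. The extension spaces below are those of Thaddeus \cite{Th}.

\begin{lem}\label{lem:walls}
Let $\rho$ be a root which is positive on the chamber of $\alpha$ and vanishes on one of its facets. Then $\M(\alpha,m)$ contains a rational curve on which $\kappa(\beta)$ has degree $\rho(\beta)$ for all $\beta$. If $\rho$ is of the first kind, such curves cover a divisor. In particular, $\kappa(\beta)$ is a K\"ahler class exactly when $\beta$ lies in the chamber of $\alpha$.
\end{lem}

\begin{proof}
Let $\alpha'$ be a general point of the facet. Suppose that $\rho$ is of the second kind. Choose $\alpha'$-stable objects $E_1,E_2$ of complementary types, with opposite determinants and traces, such that $E_1$ has parabolic degree $-\rho$. They exist because $\dot\rho(m)=0$ and the smaller moduli spaces have generic parameters. The two sheaves in the deformation complex for extensions of $E_2$ by $E_1$ differ by a twist by $L$. So the extension space has dimension at least $r(n-r)\deg L\ge2$.

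For $\alpha$ near $\alpha'$, every nonsplit extension is stable, since $E_1$ is its only proper subobject of $\alpha'$-degree zero. A line of extensions gives
\[
0\to E_1\boxtimes\mathcal O(1)\to\mathbb E\to E_2\to0,
\]
on which $\kappa(\beta)$ has degree $\rho(\beta)$.

Suppose that $\rho$ is of the first kind. After a Hecke modification, $\rho=\alpha_{p,j}-\alpha_{p,i}$, where $i<j$ are consecutive among the indices with a given mass. The residue induces a map $G_{p,i}\to G_{p,j}$. It vanishes on a divisor, because $\ell_{p,i}\ne\ell_{p,j}$. At a zero, the residue is scalar on the corresponding two-dimensional subquotient, so the line $G_{p,j}$ in it can be moved freely. This preserves stability, which may be tested at $\alpha'$. On the resulting curve $G_{p,i}=\mathcal O(1)$ and $G_{p,j}=\mathcal O(-1)$, as required.

The last assertion now follows from Proposition \ref{prop:periods}.
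\end{proof}

\section{Rigidity of the period lattice}\label{sec:lattice}

From now on $X$ is asymptotic to the Hitchin system. In this section we use modular forms to spread (A1) from $U$ to the discriminant, and we then extract a complete set of invariants of $\Lambda_X$.

\subsection{Modular forms}
Let $F$ be a Siegel modular form of weight $k$ for the automorphism group of a fiber of $(\Lambda_0,\theta)$. Write the period matrix of a fiber of $h$ as $(\Pi,\Pi\tau)$, using a symplectic basis $A_j,B_j$ and linear coordinates on $B$. Then
\[
F_X=F(\tau)/(\det\Pi)^k
\]
is a well-defined holomorphic function on the regular values. We say that a quantity has \emph{logarithmic growth} along $\{z=0\}$ if on sectors it is bounded by a power of $|\log|z||$.

\begin{lem}\label{lem:mod}
$F_X$ extends to a polynomial on $B$. The corresponding function of $\Lambda^t(b)$ is a polynomial in $(b,t)$, whose value at $t=0$ is that of $\Lambda_0$.

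Suppose that some $F_X$ is nonzero at a general point of a hypersurface $\{z=0\}$. Then the monodromy there is unipotent, the period forms have logarithmic growth, and all divisors of $X$ dominating $\{z=0\}$ have multiplicity one. In particular, $h$ has local sections there.
\end{lem}

\begin{proof}
The Hodge norm $\|\sigma\|^2$ on $T_b^*B$ is, up to a constant, the mean of $|V_\sigma|^2$ over the fiber. As $h$ is proper, it is locally bounded by the Euclidean norm. So the Euclidean covolume $v$ of $\Lambda_X$ is locally bounded below.

By the Schwarz lemma for the period map, the Hodge norms of flat cycles and their inverses have logarithmic growth. So does the Petersson norm $|F_X|^2v^k$. Thus $F_X$ has logarithmic growth, and it extends holomorphically to $B$. Its rescaling is $t^wF_X(R_{1/t}b)$ for some integer $w$. By (A1) this is bounded as $t\to0$ for $b\in U$. So the homogeneous components of $F_X$ of weight greater than $w$ vanish, which proves the first part.

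If $F_X\ne0$, then $v$ has logarithmic growth. The Hodge and Euclidean norms then agree up to logarithmic factors, so the $\lambda_\gamma$ have logarithmic growth. Suppose that $\gamma$ were an eigenvector of the monodromy with eigenvalue $e^{2\pi i\beta}$, $0<\beta<1$. Then $z^{-\beta}\lambda_\gamma$ and $z^{\beta-1}\lambda_{\bar\gamma}$ would be holomorphic. The Hodge norm of $\gamma+\bar\gamma$ would decay like a power of $|z|$, which is impossible.

Finally, $v$ is proportional to the density of the push-forward of the volume form of $X$. A divisor of multiplicity $e$ forces $v\ge c|z|^{2/e-2}$, so $e=1$.
\end{proof}

The second part applies to $\Lambda_m$ wherever the spectral curve is integral with one node. Indeed, take $A_1=\delta$. By \eqref{eq:periods}, $\lambda_\gamma$ is holomorphic for $\gamma\in\delta^\perp$. Also $\tau$ tends to a point of a corank-one boundary component of the Baily--Borel compactification. Choose $F$ nonzero at that point. Since $F(\tau)/(\det\Pi)^k$ is holomorphic, it and $\det\Pi$ are both nonzero.

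\subsection{Normal form along the discriminant}
For a single fibration, the following form is due to Hwang and Oguiso \cite{HO}. We need it uniformly in $t$. Differentials are taken along $B$.

\begin{lem}\label{lem:normal}
Let $d\ge2$. The family $\Lambda^t$ extends holomorphically to a neighborhood of $B^\circ\times\{0\}$, with value $\Lambda_0$ at $t=0$.

Let $b_0$ be a general point of a component of $\Delta$, with monodromy $T^e_\delta$. Near $(b_0,0)$ there is a real symplectic basis with $A_1=\delta$ such that all period forms except $\lambda_{B_1}$ are holomorphic, $\lambda_{A_j}=da_j$ for coordinates $a_j(b,t)$, and
\begin{equation}\label{eq:normal}
\lambda_{B_1}=\frac{\log P(a_1,t)}{2\pi i}\,da_1+\text{holomorphic},\qquad
P(a,t)=a^e+\sum_{j=2}^ec_jt^ja^{e-j}.
\end{equation}
The polynomial $P$ is determined by $X$, $b_0$ and $\delta$.
\end{lem}

\begin{proof}
Let $W_0\subset B\times\C$ be the open set on which the polynomial attached to some cusp form is nonzero. It contains $B^\circ\times\{0\}$. Ratios of modular forms extend the period map to $W_0$, with values in the interior of the moduli space of abelian varieties.

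At a general point of a divisor of critical values in $W_0\cap\{t\ne0\}$, the monodromy is therefore finite. It is unipotent by Lemma \ref{lem:mod}, hence trivial, and the period forms extend. They still span a lattice, as the $F_X$ are finite. By Hartogs' theorem the lattice extends over $W_0\cap\{t\neq0\}$. The monodromy around the connected divisor $t=0$ is trivial, since it is so over $U$. The negative Laurent coefficients in $t$ of the period forms vanish on $U$, hence everywhere. This proves the first claim.

On a small polydisc $W$ around $(b_0,0)$ some modular form is nonzero. So the period map extends to $W$, with values in a small neighborhood of a boundary point attached to $\delta$. The group $\pi_1(W\cap W_0)$ preserves $\pm\delta$. It is generated by meridians, which may be taken where $t\neq0$. Each meridian $T$ is unipotent by Lemma \ref{lem:mod}. By the nilpotent orbit theorem, the image of $T-1$ is the isotropic space of the limiting boundary component. So $T$ is a power of $T_\delta$, by Lemma \ref{lem:disc}(2).

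It follows that the forms $\lambda_\gamma$ with $\gamma\in\delta^\perp$ are single-valued, and they extend to $W$ by Lemma \ref{lem:mod}. The $\lambda_{A_j}=da_j$ are independent at $(b_0,0)$. By symmetry, every $\tau_{ij}$ except $\tau_{11}$ is holomorphic. The function $q=e^{2\pi i\tau_{11}}$ is single-valued and bounded, hence holomorphic. At $t=0$ it vanishes to order $e$ on $\Delta$.

Since $\lambda_{B_1}=\sum_j\tau_{1j}\,da_j$ is closed,
\[
\partial_{a_j}\log q=2\pi i\,\partial_{a_1}\tau_{1j}\qquad(j\ge2),
\]
and the right side is holomorphic. So $q$ is a unit times a function of $(a_1,t)$. By Weierstrass preparation it is a unit times a monic polynomial $P(a_1,t)$ of degree $e$. Add a function of $t$ to $a_1$ to remove the subleading coefficient. This determines $a_1$ and $P$. The identity $R_s^*\Lambda^{st}=s\Lambda^t$ then gives $P(sa,st)=s^eP(a,t)$.
\end{proof}

For $d\ge2$, fix a general point and a vanishing cycle on each $H_p$. Let
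\[
c(X)\in\C^{N(n-1)}
\]
be the list of the coefficients $c_2,\dots,c_n$ at these points.

For $d=1$, the lattice is determined by the Weierstrass invariants $g_2(b)$ and $g_3(b)$. By Lemma \ref{lem:mod}, these are polynomials whose top-weight terms are those of $\Lambda_0$. Their degrees are at most $(2,3)$ for $n=2$, and at most $(2,4)$ for $n=3$. There are respectively $5$ and $7$ coefficients of lower weight. Translate $b$ to remove the coefficient following a fixed nonzero top-weight term. Let $c(X)$ be the remaining $N(n-1)$ coefficients.

\subsection{Comparison of two lattices}

\begin{prop}\label{prop:rigid}
If $c(X)=c(X')$, then $\Lambda_X=\Lambda_{X'}$ after composing one fibration with a polynomial automorphism of $B$. This automorphism differs from the identity by terms of lower weight, so it preserves Definition \ref{def:asy} after $U$ is shrunk.
\end{prop}

\begin{proof}
For $d=1$ this holds by construction. Let $d\ge2$, and suppose that over $B^\circ$
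\[
\lambda_\gamma-\lambda'_\gamma=t^k\mu_\gamma+O(t^{k+1}),\qquad k\ge1.
\]
Then $\mu$ is a closed $\V$-valued $1$-form of weight $1-k$.

\emph{Local primitives.} Work near the chosen point of a component of $\Delta$. Both lattices satisfy \eqref{eq:normal} with the same $P$. Modulo $t^k$, the difference $a_1-a_1'$ is a function of $t$ alone. If its leading term were $st^j$ with $j<k$, the $t^j$-coefficient of $\tau_{11}-\tau_{11}'$ would have the pole $es/(2\pi ia_1)$. Hence $a_1\equiv a_1'$ modulo $t^k$.

A primitive of $\lambda_{B_1}$ is $Q(a_1,t)$ plus a holomorphic function, where $2\pi i\,\partial_aQ=\log P$. The same $Q$ serves for $X'$. Choose the remaining constants of integration so that all primitives agree modulo $t^k$. Let $\dot a_\gamma$ be the $t^k$-coefficient of their difference. Then $d\dot a=\mu$, and
\begin{equation}\label{eq:shape}
\dot a_\gamma\ \ (\gamma\in\delta^\perp)\qquad\text{and}\qquad \dot a_{B_1}-\frac{e\log a_1}{2\pi i}\,\dot a_{A_1}\qquad\text{are holomorphic.}
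\end{equation}
In particular, $\dot a$ is a single-valued section of $\V\otimes\mathcal O$ on the punctured neighborhood.

\emph{A global primitive.} By Lemma \ref{lem:H2}(2), $\mu$ has a unique primitive $\dot a$ on $B^\circ$. By uniqueness it has weight $1-k$. It differs from each local primitive by a flat section vanishing on $\delta$, so it still satisfies \eqref{eq:shape}. Pair it with the period forms at $t=0$:
\[
\sigma=\sum_j\big(\dot a_{A_j}\lambda_{B_j}-\dot a_{B_j}\lambda_{A_j}\big).
\]
This is a holomorphic $1$-form on $B^\circ$ of weight $2-k$. The logarithms in \eqref{eq:normal} and \eqref{eq:shape} cancel. So $\sigma$ extends across one point of each component of $\Delta$, and hence to $B$. Every coordinate on $B$ has weight at least two, so $\sigma=0$.

\emph{Change of coordinates.} Define $\xi$ by $\lambda_{A_j}(\xi)=\dot a_{A_j}$. The equation $\sigma=0$ says that $\dot a_\gamma=\lambda_\gamma(\xi)$ for every $\gamma$. Thus $\xi$ is a global vector field on $B^\circ$, and $\mu_\gamma=\mathcal L_\xi\lambda_\gamma$. By \eqref{eq:shape} it extends to $B$. It has weight $-k$, so $\exp\xi$ is a polynomial automorphism, and
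\[
R_t\circ\exp(\xi)\circ R_{1/t}=\exp(t^k\xi).
\]
Pulling back $\Lambda_{X'}$ by $\exp\xi$ preserves $c(X')$, and makes the lattices agree modulo $t^{k+1}$.

There are no nonzero vector fields of weight less than $-n$. After finitely many steps the lattices therefore agree to all orders in $t$, and so they agree.
\end{proof}

\section{From the period lattice to the fibration}\label{sec:torsor}

A period lattice determines a fibration only up to a torsor. In this section we show that the K\"ahler form leaves no room for a nontrivial one.

\begin{prop}\label{prop:bimero}
Suppose $\Lambda_X=\Lambda_m$, and let $(\alpha,m)\in\cR$. There is a bimeromorphic map $\Psi:X\dashrightarrow\M(\alpha,m)$ over $B$ with $\Psi^*\Omega=\Omega+h^*\vartheta$, for a closed holomorphic $2$-form $\vartheta$ on $B$. It is an isomorphism in codimension one.
\end{prop}

It suffices to find a bimeromorphic $\Psi$ commuting with the vertical flows. The difference of the symplectic forms is then pulled back from the regular values. The form $\vartheta$ extends to $B$ by means of local sections and Hartogs' theorem. So $\Psi$ preserves the volume form $\Omega^d$, and neither $\Psi$ nor its inverse contracts a divisor.

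For $d=1$, triviality of $K_X$ excludes multiple fibers and $(-1)$-curves. By Kodaira's theory \cite[V.9--11]{BHPV}, $X$ is a twist of its Jacobian fibration. The twist is trivial, because $H^1(\C,\mathcal O)=0$ and constructible sheaves on $\C$ have no $H^2$. The same applies to $\M(\alpha,m)$, so $\Psi$ exists and is biholomorphic. We assume $d\ge2$ in the rest of this section.

\subsection{Flat sections}
Let $B'\subset B$ be the locus where $h$ and the spectral curve are both smooth. Locally over $B'$, the real torus $\T=(\Lambda_m\otimes\R)/\Lambda_m$ acts holomorphically on $X$. Let $\bar\omega$ be the average of $\omega$, and let $V_\gamma$ be the real generators of the action. The forms $\iota_{V_\gamma}\bar\omega$ are closed, say locally equal to $dx_\gamma$. Their common kernel is the $\bar\omega$-orthogonal complement of the fibers, which is complex. Its leaves are thus holomorphic sections, which we call \emph{flat}. Two flat sections differ by an element of $\T$, so their holonomy is a class
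\[
\epsilon\in H^1(B',\T).
\]

\begin{lem}\label{lem:flat}
Let $s_0$ be a holomorphic section of $h$ near a general point of a component $\{z=0\}$ of $B\setminus B'$. Then $s_0-\nu$ is flat for some $1$-form $\nu$ which is holomorphic across $z=0$. In particular, $\epsilon$ vanishes on the meridian.
\end{lem}

\begin{proof}
By Lemma \ref{lem:disc}, the spectral curve has at most one node. Let $\delta$ be its vanishing cycle, with $\delta=0$ if it is smooth. For integral $\gamma\in\delta^\perp$ the form $\lambda_\gamma$ is holomorphic. So $V_\gamma$ generates a circle action which extends over the singular fibers.

Average $\omega$ over this circle only, and contract with $V_\gamma$. The result is a bounded closed $1$-form whose $\T$-average is $dx_\gamma$. Pull it back to $T^*B$ by $\sigma\mapsto s_0+\sigma$, and let $u$ be a primitive. Then $|u|\le C(1+|\sigma|)$. Up to a constant, $x_\gamma(s_0(b))$ is the mean of $u$ over a fundamental parallelepiped of $\Lambda_m(b)$, so it has logarithmic growth. It is also single-valued. Indeed, monodromy shears the parallelepiped along $\lambda_\delta$, and $u$ is $\lambda_\delta$-periodic because $\theta(\gamma,\delta)=0$.

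Write a multivalued flat section as $s_0-\nu$. The monodromy of $\nu$ is a real period orthogonal to $\delta^\perp$, hence a multiple of $\lambda_\delta$. After subtracting a real multiple of $\lambda_{B_1}$, we may assume that $\nu=\sum w_j\lambda_{A_j}$ is single-valued. Write $w=\xi+\tau\eta$ with $\xi,\eta$ real. The $\eta_j$ are affine functions of the $x_{A_j}\circ s_0$. So $\im w=(\im\tau)\eta$ has logarithmic growth, and $w$ extends holomorphically.
\end{proof}

\subsection{The holonomy}
Let $\cC\to B$ be the universal spectral curve. Its points over $D$ form finitely many sections $e_a$. A real divisor $\sum x_ae_a$ of degree zero has a multivalued Abel--Jacobi integral. The Prym component of this integral is a multivalued holomorphic $1$-form $\nu_x$ on $B'$. The next proof is a topological version of the Artin--Tate comparison of Tate--Shafarevich and Brauer groups.

\begin{lem}\label{lem:hol}
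The class $\epsilon$ is the monodromy of some $\nu_x$, reduced modulo $\Lambda_m$.
\end{lem}

\begin{proof}
We use $\R/\Z$ coefficients. The inclusion $\T\subset H^1(\Sigma_b)$ is injective on $H^1(B',\cdot)$, since the quotient is constant and its sections lift by pull-back from $C$. Fix a section $e_0$ over a point $p$. By the Leray spectral sequence, $\epsilon$ corresponds to a unique class $\beta\in H^2(\cC|_{B'})$ vanishing on the fibers and on $e_0$. It suffices to show that $\beta$ vanishes off the sections $e_a$. For then $\beta=\sum x_a[e_a]$, and the $x_a$ have real lifts with sum zero.

Let $\cC^\times\subset\cC$ be the part over $C\setminus D$. It is an affine bundle over the total space of $L|_{C\setminus D}$, so $H^2(\cC^\times)=0$. Subsets of codimension two do not affect $H^2$. So we need only show that $\beta$ has no residue in $\cC^\times$ over any component $Z$ of $B\setminus B'$.

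By Lemma \ref{lem:flat}, the residue vanishes locally over general points of $Z$. As the general curve over $Z$ is irreducible, the residue is pulled back from an open subset of $Z$. If $e_0$ passes through a smooth point of that curve, then $e_0^*\beta=0$ shows that the residue vanishes.

This leaves only the locus $H$ of curves singular at $e_0$. It is empty if the corresponding mass is simple. Otherwise it is an affine hyperplane which tends to $H_p$ under rescaling. Since $L^n(-D)$ is very ample, $\cC^\times|_H$ is again an affine bundle over $L|_{C\setminus D}$. So the last residue is a class in $H^1(C\setminus D)$, and it vanishes on a general curve in $H$. By Lemma \ref{lem:disc}(3) and rescaling, it is zero unless $(g_C,n,N)=(0,2,5)$. In that case we may take a simple mass unless $m=0$. The remaining case follows from the next lemma.
\end{proof}

\begin{lem}
Let $(g_C,n,N)=(0,2,5)$ and $m=0$. For some $p$, the class $\epsilon$ vanishes on a punctured tube around $H_p\setminus\{0\}$.
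\end{lem}

\begin{proof}
Here $B=\C^2$ has weights $(2,2)$, and $\Delta$ consists of the five lines $H_p$. Lift the Euler field along the flat sections. In the charts $\sigma\mapsto s_0-\nu+\sigma$ of Lemma \ref{lem:flat}, the lift generates the action on $T^*B$ that gives the canonical form weight one. So it extends to $X$ by Hartogs' theorem. Its flow from $1$ to $-1\in\C^\times$ acts on the fibers with linear part $-1$, and so is an involution. We obtain a $\C^\times$-action on $X$, for which a symplectic form $\Omega-h^*\vartheta$ has weight one.

The flat sections fixed by the meridian $T_\delta^2$ of $H_p$ form two tori. If $-1$ preserves them, then it has a fixed point in each, and the lemma follows. Suppose that it exchanges them for every $p$. Sections in one torus differ by holomorphic $1$-forms. By Lemma \ref{lem:flat}, every irreducible component of $h^{-1}(H_p)$ is met by a flat section. As $\C^\times$ preserves each component, all the divisors $h^{-1}(H_p)$ are irreducible. The decomposition theorem for K\"ahler morphisms \cite{Sa} and Lemma \ref{lem:H2} then give $b_1(X)=0$ and $b_2(X)=1$.

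Consider the moment map of the circle for an invariant K\"ahler form. It is a perfect Morse--Bott function on $\{|h|\le1\}$, with outward gradient on the boundary. The weights at a fixed point come in pairs $k,1-k$. So the minimum is a compact surface $S$ with attracting set $T^*S$, a fixed curve has index two, and an isolated fixed point has index four. Hence $b_1(S)=0$, $b_2(S)=1$, and there are no fixed curves.

Thus $X\setminus T^*S$ has real codimension four, and $T^*S$ has the same holomorphic functions as $B$. This gives $H^0(T_S)=0$ and $H^0(\mathrm{Sym}^2T_S)\neq0$. But $S$ is $\mathbb P^2$ or a ball quotient \cite[V.1]{BHPV}. The first contradicts the equality, and the second contradicts the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bimero}]
By Lemma \ref{lem:hol}, a flat section minus $\nu_x$ is a single-valued holomorphic section $s$ over $B'$. Let $s_\M$ be the rational section of $\M(\alpha,m)$, and put $\Psi(s+\sigma)=s_\M+\sigma$.

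Work near a general point of a component of $B\setminus B'$. A multiple of each $e_a-e_0$ extends to a section of the generalized Jacobian. So $\nu_x$ is a holomorphic form plus a real period. By Lemma \ref{lem:flat}, we can write $s=s_1+r\lambda_{B_1}$, with $s_1$ a holomorphic local section and $r\in\R$. We may take $r=0$ if the curve is smooth. Otherwise $r$ is rational, because $s$ is single-valued. So $\Psi\circ s_1$ is a torsion translate of $s_\M$, and is meromorphic.

The fiberwise graphs of $\Psi$ are subtori through the points $(s_1(b),\Psi s_1(b))$. A subtorus is isolated among the cycles through a given point. So these graphs are dense in an irreducible component of the space of relative cycles through these points. That component is proper over the base by Fujiki's theorem for K\"ahler morphisms \cite{Fu}. Hence the graph of $\Psi$ has analytic closure.

Thus $\Psi$ is meromorphic outside the preimage of a set of codimension two. This preimage has codimension two, since $h$ is equidimensional \cite{Ma1}. So $\Psi$ extends by Levi's theorem.
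\end{proof}

\section{Surjectivity}\label{sec:surj}

We now find the parameters of $X$: first the masses, then the weights.

\begin{prop}\label{prop:mass}
After a change of coordinates as in Proposition \ref{prop:rigid}, $\Lambda_X=\Lambda_m$ for some $m$.
\end{prop}

\begin{proof}
For $\M(\alpha,m)$ we have $\Lambda^t=\Lambda_{tm}$, so (A1) holds. Only (A1) has been used so far, so $c(m)=c(\M(\alpha,m))$ is defined. It is holomorphic near $m=0$. For $d=1$ this holds because $g_2$ and $g_3$ are. For $d\ge2$, the Weierstrass polynomial in Lemma \ref{lem:normal} can be formed with $m$ as parameter in place of $t$. The components of $c(m)$ are homogeneous of positive degree, so they are polynomials.

Suppose $c(m)=0=c(0)$. By Propositions \ref{prop:rigid} and \ref{prop:bimero}, $\M(\alpha,m)$ is isomorphic in codimension one to some $\M(\alpha',0)$, with cohomologous symplectic forms. Proposition \ref{prop:periods} gives $m\cdot\ell=0$, so $m=0$. Thus $c$ is a finite map between affine spaces of dimension $N(n-1)$, and it is onto. Choose $m$ with $c(m)=c(X)$, and apply Proposition \ref{prop:rigid}.
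\end{proof}

\begin{prop}\label{prop:weight}
One can choose $\alpha$ with $(\alpha,m)\in\cR$ so that $\Psi:X\to\M(\alpha,m)$ is biholomorphic and preserves the K\"ahler class.
\end{prop}

\begin{proof}
An isomorphism in codimension one identifies second cohomology groups. By Lemma \ref{lem:H2} and (A1), the K\"ahler class of $X$ is $4\pi^2\kappa(\alpha)$ for a unique $\alpha\in\ft^N$. If $d=1$, then $\Psi$ is already biholomorphic, and Lemma \ref{lem:walls} finishes the proof.

Let $d\ge2$. Stability is automatic over integral spectral curves. So the spaces $\M(\alpha',m)$ for different chambers agree outside codimension two, with the same tautological classes. Over a large ball in $B$, resolve $\Psi$ by maps $f:Y\to X$ and $f':Y\to\M(\alpha',m)$. Then
\[
4\pi^2f'^*\kappa(\alpha)-f^*[\omega]=[Z]
\]
for a real divisor $Z$ which is exceptional for both maps. Since $-Z$ is $f'$-nef, the negativity lemma gives $Z\ge0$. So $\kappa(\alpha)$ is positive on each compact curve meeting the open set where $\Psi^{-1}$ is an isomorphism. Apply this with $\alpha'$ next to each facet of $\fa_m$, to the curves of Lemma \ref{lem:walls} which cover a divisor. We get $\alpha\in\fa_m$.

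Now take $\alpha'$ in a chamber whose closure contains $\alpha$. Then $\kappa(\alpha)$ is a limit of K\"ahler classes on $\M(\alpha',m)$. So $Z$ is $f$-nef, and the negativity lemma gives $Z=0$. Every curve contracted by $f'$ is therefore contracted by $f$, and $\Psi^{-1}$ is holomorphic. It is bimeromorphic and preserves volume forms, so it is an isomorphism. Now $\kappa(\alpha)$ is K\"ahler on $\M(\alpha',m)$, and Lemma \ref{lem:walls} places $\alpha$ in the chamber of $\alpha'$.
\end{proof}

\section{Identification of the metric}\label{sec:metric}

We now have two hyperk\"ahler metrics in the same K\"ahler class on $X=\M(\alpha,m)$. In this section we show that they differ by a vertical flow. Call a K\"ahler form \emph{compatible} if it belongs to a hyperk\"ahler structure with holomorphic symplectic form $\Omega+h^*\vartheta$, for some $\vartheta$. Vertical flows preserve this property.

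\subsection{Potentials and fiber integrals}
The isomorphism $j$ in the next proof is Matsushita's \cite{Ma2}.

\begin{lem}\label{lem:ddc}
Let $\omega,\omega'$ be cohomologous K\"ahler forms over a Stein open subset of $B$. After pulling back $\omega'$ by the flow of a holomorphic $1$-form, we have $\omega'=\omega+dd^c\psi$.
\end{lem}

\begin{proof}
The map $j:\Omega^1_B\to R^1h_*\mathcal O_X$, $\sigma\mapsto[\iota_{V_\sigma}\omega']$, is an isomorphism over the regular values. Up to a nonzero constant, $\zeta\mapsto h_*(\zeta\wedge\Omega\wedge\omega'^{d-1})$ is a left inverse. Since $K_X$ is trivial, $R^1h_*\mathcal O_X$ is torsion-free \cite{Ko}. So $j$ is an isomorphism.

Write $\omega'-\omega=da$ with $a$ real. By Cartan's formula, the flow of $\sigma$ adds $j(\sigma)$ to $[a^{0,1}]\in H^1(\mathcal O_X)$. Choose $\sigma$ so that the sum vanishes.
\end{proof}

\begin{lem}\label{lem:pos}
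Let $\omega,\omega'$ be compatible, and cohomologous on the fibers. Then $h_*((\omega'-\omega)\wedge\omega^d)\ge0$ over the regular values. More precisely, let $W$ be the preimage of a holomorphic disc. Let $v$ be a vertical $\omega$-unit vector orthogonal to $\ker(\Omega|_W)$. Then on the disc
\[
h_*\big((\omega'-\omega)\wedge\omega^d\big)\ \ge\ \frac1{d+1}\,h_*\Big(\big(|v|_{\omega'}-|v|_{\omega'}^{-1}\big)^2\,\omega^{d+1}\Big).
\]
\end{lem}

\begin{proof}
The forms $h^*\vartheta$ vanish on $W$. Put $\eta=\omega'-\omega$ and $Q=\ker(\Omega|_W)$. Then $TW$ is the orthogonal sum of $Q$, $\C v$ and $\C Jv$. So on $W$
\[
(d+1)\,\eta\wedge\omega^d=\big(\tr_Q\eta+|v|^2_{\omega'}+|Jv|^2_{\omega'}-2\big)\,\omega^{d+1}.
\]
The first term is absent if $d=1$. Otherwise it is a constant multiple of $\eta\wedge\omega^{d-2}\wedge\Omega\wedge\bar\Omega$. Write $\Omega|_W=h^*dz\wedge\chi$. On each fiber $\chi$ is closed and $\eta$ is exact, so this term has fiber integral zero. Finally, compatibility of $\omega'$ gives
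\[
|v|_{\omega'}\,|Jv|_{\omega'}\ge|\Omega(v,Jv)|=1.\qedhere
\]
\end{proof}

If $\omega'=\omega+dd^c\psi$, then Aubin's functional on the fibers is
\[
\mathcal I(\omega,\omega')=h_*\big(\psi\,(\omega^d-\omega'^d)\big)\ge0 .
\]
It depends only on the restrictions of the two forms to each fiber, and it vanishes exactly where these agree. We have
\begin{equation}\label{eq:psh}
dd^c\mathcal I=h_*\big((\omega'-\omega)\wedge\omega^d\big)+h_*\big((\omega-\omega')\wedge\omega'^d\big).
\end{equation}
For compatible forms, both terms are nonnegative by Lemma \ref{lem:pos}.

\subsection{Decay along rays}

\begin{lem}\label{lem:decay}
Let $\omega$ be compatible and satisfy {\rm(A1)} and {\rm(A2)}. Let $\omega_{\mathrm{fl}}$ be the flat form on the fibers in the same class. Then $\mathcal I(\omega_{\mathrm{fl}},\omega)(R_{1/t}b)\to0$ as $t\to0$, for each $b\in U$.
\end{lem}

\begin{proof}
Over $R_{1/t}U$, a holomorphic section determines a semi-flat form $\omega_{\mathrm{sf}}$, which is compatible \cite{Fr}. By Lemma \ref{lem:ddc}, the section can be chosen so that $\omega=\omega_{\mathrm{sf}}+dd^c\psi$. Let $u=\mathcal I(\omega_{\mathrm{sf}},\omega)$, pulled back to $U$. By (A1) the flat fibers stay in a compact family. The metric on the base pulls back to $|t|^{-2}g_t$, where $g_t$ converges smoothly.

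Let $G$ be the matrix of $\omega$ on a fiber, relative to $\omega_{\mathrm{fl}}$. For a constant unit vector $v$, the function $s=G(v,v)$ has mean one. With the fiber volume normalized to one, Cauchy--Schwarz gives
\[
\int(s-1)^2/s\ \ge\ \Big(\int|s-1|\Big)^2 .
\]
Averaging Lemma \ref{lem:pos} over all directions and using \eqref{eq:psh}, we get
\[
|t|^2\Delta_{g_t}u\ge c\,\|G-1\|_{L^1}^2 .
\]

Let $\psi_0$ be $\psi$ minus its fiberwise mean. It is $\omega_{\mathrm{fl}}$-plurisubharmonic, so $\psi_0\le C$ and $\int e^{-c\psi_0}\le C$. By (A2), its fiberwise Laplacian is bounded by a power of $1/|t|$, and hence so is its gradient. Thus $\psi_0\le\inf\psi_0+1$ on a ball of radius $|t|^C$, and the integral bound gives $|\psi_0|\le C|\log|t||$. Since $\det G$ has mean one,
\[
u\le C\,\|\psi_0\|_\infty\int(1-\det G)_+\le C\,|\log|t||\;\|G-1\|_{L^1}.
\]
So $\Delta_{g_t}u\ge Au^2$, with $A=c\,(|t|\log|t|)^{-2}$. On a fixed ball of radius $r$ about $b$, compare $u$ with the supersolution $CA^{-1}(r^2-|\cdot-b|^2)^{-2}$. This gives $u(b)\le C(|t|\log|t|)^2$.
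\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We saw that $\M(\alpha,m)$ satisfies (A1). To prove (A2), fix a disc in $C\setminus D$. Up to a constant, each coordinate of $h$ is the integral of a coefficient of the characteristic polynomial of $\varphi$ against a test form supported in this disc. So $|dh|\le C(1+\sup|\varphi|)^{n-1}$, with the supremum taken over the disc. Simpson's estimate \cite{Si}, \cite[\S2]{Mo} bounds this supremum linearly by the eigenvalues of $\varphi$ on a larger disc. These are $O(1/|t|)$, which proves (A2).

Conversely, let $X$ be asymptotic to the Hitchin system. By Propositions \ref{prop:mass} and \ref{prop:weight} and Lemma \ref{lem:ddc}, we may identify $X$ with some $\M(\alpha,m)$ over $B$, in such a way that the Hitchin forms are
\[
\omega'=\omega+dd^c\psi,\qquad \Omega'=\Omega+h^*\vartheta .
\]
Let $u=\mathcal I(\omega,\omega')$. The functional $\mathcal I$ satisfies a triangle inequality up to a dimensional constant \cite[Theorem 1.8]{BBEGZ}. So Lemma \ref{lem:decay}, applied to both metrics, gives $u(R_sb)\to0$ as $s\to\infty$, for $b\in U$.

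The function $s\mapsto u(R_sb)$ is defined off a finite subset of $\C$. It is nonnegative and locally bounded, and it is subharmonic by \eqref{eq:psh}. By the maximum principle it vanishes. So over an open subset of $B$ we have $u=0$, and $\psi$ is pulled back from the base. There, the two nonnegative terms of \eqref{eq:psh} are opposite nonzero multiples of $dd^c\psi$. Hence $\omega'=\omega$ on an open subset of $X$.

Ricci-flat K\"ahler metrics are real analytic, so $\omega'=\omega$ everywhere. The orthogonal complement of the fibers is Lagrangian for both $\Omega$ and $\Omega'$. This gives $\vartheta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D4}]
By Chen--Chen \cite[Theorems 1.2--1.4]{CC}, after a rotation $X$ is a rational elliptic surface minus an $I_0^*$ fiber, and this fiber is the polar divisor of $\Omega$. Scale the metric so that the fibers have area $4\pi^2$. In the Weierstrass model, $\Lambda_X$ is asymptotic to $\mathrm{const}\cdot b^{-1/2}(\Z+\tau\Z)\,db$. After a linear change of $b$, this is $\Lambda_0$ for the four branch points of $\C/(\Z+\tau\Z)\to\mathbb P^1$. So (A1) holds.

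The function $|h|$ is comparable to the square of the distance from a fixed point. The gradient estimate for harmonic functions then gives (A2), and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
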